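\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Th}{\widehat{\mathbb{T}}}
\newcommand{\Yh}{\widehat{Y}}
\newcommand{\Xh}{\widehat{\mathcal{X}}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
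\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lat}{\operatorname{Lat}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}

\begin{abstract}
Let $G$ be a finite subgroup of $SL(3,\C)$ and let $Y$ be a projective
crepant resolution of $\C^3/G$. When $G$ is polyhedral, Bryan and
Gholampour enumerate the BPS states of $Y$ by a root system. We treat
all the groups for which $Y$ contains a compact surface, and we find a
quantum integrable system in place of the root system. To each compact
exceptional divisor we attach a Laurent polynomial in the quantum torus
of the McKay quiver. We prove that these polynomials are a complete set
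of commuting Hamiltonians and that every projective crepant resolution
diagonalizes them. The eigenvalues are the generating functions for
refined BPS states with one leg on a compact divisor. For abelian $G$
the Hamiltonians are those of Goncharov and Kenyon.
\end{abstract}

\title[Quantum McKay and integrable systems]{The Quantum McKay
Correspondence as a quantum integrable system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec: intro}

Let $G$ be a finite subgroup of $SL(3,\C)$ acting on $V=\C^3$, and let
\[
\pi:Y\to X=V/G
\]
be a projective crepant resolution, for instance the $G$-Hilbert
scheme. One would like to read off the geometry of $Y$ from the group.
For divisors this was achieved by Ito and Reid \cite{IR}:

\bigskip
\noindent\textbf{Classical McKay Correspondence:}
\[
\{\text{Conjugacy classes of age one}\}\longleftrightarrow
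\{\text{Exceptional divisors of }\pi\}.
\]
\smallskip

\noindent The compact divisors $E_1,\dots,E_r$ correspond to the classes
which do not have $1$ as an eigenvalue.

Bryan and Gholampour \cite{BG} asked the same question for curve
counts and answered it for $G\subset SO(3)$. There the BPS states are
finite in number and are indexed by the positive roots of an ADE root
system. They also showed that $r=0$ only for the subgroups of $SO(3)$
and $SU(2)$. For every other group, curves move in compact surfaces,
and the BPS spectrum is already infinite for $G=\Z_3$. One can still
hope for a finite object, built from the representations of $G$, which
generates the infinitely many invariants. We construct such an object
for the BPS states with one leg on a compact divisor.

\bigskip
\noindent\textbf{Quantum McKay Correspondence for $r>0$:}
\[
\left\{\begin{array}{c}
\text{Eigenvalues of the quantum}\\
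\text{Hamiltonians } H_1,\dots,H_r \text{ of } G
\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}
\text{Refined BPS series of}\\
\text{the divisors } E_1,\dots,E_r
\end{array}\right\}
\]
\smallskip

The Hamiltonian $H_j$ is a Laurent polynomial in non-commuting
variables indexed by the irreducible representations of $G$. It counts
$G$-equivariant modules supported on a curve through the origin of $V$.
Our method is to complete this curve to a rigid rational curve in a
larger Calabi-Yau threefold, and then to pass from modules to sheaves
on the resolution by two tilts. Each tilt changes the generating
function by a conjugation which does not depend on the curve. The steps
are outlined in \S\ref{subsec: overview}.

\subsection{The main result}

Let $R(G)$ be the representation ring and let $\delta$ be the regular
representation. Put $N_\Z=R(G)/\Z\delta$ and $N=N_\Z\otimes\Q$. The
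antisymmetric part of the McKay quiver,
\[
\langle a,b\rangle=\dim\Hom_G(a\otimes V,b)-\dim\Hom_G(b\otimes V,a),
\]
is a skew form on $N$ of rank $2r$ (Lemma~\ref{lem: form}). The
\emph{quantum torus} $\T$ of $G$ is the algebra over
$\bigcup_n\Q(v^{1/n})$ with basis $\{x^\gamma\}_{\gamma\in N}$ and
product
\[
x^\alpha x^\gamma=v^{\langle\alpha,\gamma\rangle}x^{\alpha+\gamma}.
\]
We call its elements Laurent polynomials.

By a \emph{module} we mean a $G$-equivariant $\C[V]$-module. Let
$\theta\in\Hom(N,\Q)$. A module of class $\delta$ is $\theta$-stable if
$\theta$ is positive on its proper non-zero submodules. The generic
$\theta$ fall into finitely many open convex chambers. For each chamber
$\mathfrak c$ the moduli space $Y$ of stable modules is a projective
crepant resolution of $X$. We normalize its universal family
$\cR=\bigoplus_\rho\cR_\rho\otimes\rho$ so that the invariant part is
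$\O_Y$. The functor
\[
\Phi=R\Gamma(\cR\otimes-):D^b(Y)\to D^b([V/G])
\]
is an equivalence \cite{BKR}, \cite[Theorem~2.5]{CI}. Every projective
crepant resolution arises from some chamber \cite{Yam}.

Let $Z=\pi^{-1}(0)$. Through $\Phi$, a complex supported on $Z$ has a
class in $N$. A point has class zero, and a curve $\beta$ has class
$\sum_\rho\deg(\cR_\rho|_\beta)\,\rho$, which we again call $\beta$. Let
\[
N^+=\{\gamma\in N_\Z:\ \theta(\gamma)\ge0\text{ for all }
\theta\in\mathfrak c\},
\]
and let $\Th\supset\T$ be the algebra of series whose exponents lie in
finitely many translates of $N^+$.

\begin{defn}\label{defn: probe}
A \emph{probe} for $E_j$ is a smooth variety $\Yh$ containing $Y$ as an
open set, together with a smooth compact rational curve $C\subset\Yh$,
such that:
\begin{enumerate}[(i)]
\item the volume form of $Y$ extends to $\Yh$ without zeros or poles,
and the exceptional locus of $\pi$ is closed in $\Yh$;
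\item $C$ has normal bundle $\O(-1)\oplus\O(-1)$ and meets the
exceptional locus once, transversely, at a general point $p\in E_j$;
\item some line bundle on $\Yh$ is trivial on $Y$ and has degree one on
$C$.
\end{enumerate}
\end{defn}

Probes exist (Lemma~\ref{lem: probe}). Replacing $Y\subset\Yh$ by $[V/G]$
gives an orbifold $\Xh$. The resolutions of $X$ all agree near $p$, so
one probe serves for all chambers.

A \emph{lattice} is a coherent sheaf on $\Xh$ which has no non-zero
subsheaf of finite length and is isomorphic to $\O_C$ away from the
origin. Near the origin, it is a finitely generated non-zero submodule of
the ring of rational functions on the preimage of $C$ in $V$. We assign
classes $[L]\in N$ to lattices by requiring
\begin{equation}\label{eqn: class}
[L]-[L']=[L/L'],\qquad \langle[L],[A]\rangle=\chi(L,A)
\end{equation}
for $L'\subset L$ and for all modules $A$ of finite length at the origin.
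Such an assignment exists, and it is unique up to adding a fixed element
of the kernel of the form. The lattices of class $\gamma$, taken up to
the twist by the line bundle in (iii), form a projective variety
$\Lat_j(\gamma)$. It is empty for all but finitely many $\gamma$
(Lemma~\ref{lem: finite}).

We write $[\,\cdot\,]_\vir\in\Z[v^{\pm1}]$ for the weight polynomial with
coefficients in the Donaldson-Thomas sheaf of vanishing cycles
(\S\ref{subsec: virtual}). A single rigid object has weight $1$, and the
value at $v=-1$ is the Euler characteristic weighted by the Behrend
function.

\begin{defn}\label{defn: H}
The \emph{Hamiltonian} of $E_j$ is
\[
H_j=\sum_{\gamma\in N}[\Lat_j(\gamma)]_\vir\;x^\gamma\in\T .
\]
\end{defn}

On the resolution side, let $M_j(\beta)$ be the space of stable sheaves
on $\Yh$ which are supported on $Z\cup C$ and have curve class $C+\beta$
and Euler characteristic one. Following Katz \cite{Katz}, we define the
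refined BPS invariants and their generating function by
\[
\Omega_j(\beta)=[M_j(\beta)]_\vir,\qquad
\W_j=\sum_\beta\Omega_j(\beta)\,x^{c_j+\beta}\in\Th .
\]
Here $c_j$ is the class of the lattice corresponding to the sheaf $\O_C$
on $\Yh$. We have $\Omega_j(0)=1$. The monomials occurring in
$\W_1,\dots,\W_r$ all commute with one another.

\begin{thm}\label{thm: main}
Let $G$ be a finite subgroup of $SL(3,\C)$ and let $Y$ be the crepant
resolution given by a chamber $\mathfrak c$. There is a series
\[
\Psi=1+\sum_{0\ne\gamma\in N^+}\Psi_\gamma\,x^\gamma,\qquad
\Psi_\gamma\in\Q(v),
\]
depending only on $\mathfrak c$, such that for every $j$ and every probe
for $E_j$,
\[
\Psi\,H_j\,\Psi^{-1}=\W_j .
\]
\end{thm}

\begin{thm}\label{thm: integrable}
The Laurent polynomials $H_1,\dots,H_r$ form a quantum cluster
integrable system. Namely:
\begin{enumerate}[(i)]
\item they commute, and they are algebraically independent over the
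center of $\T$;
\item their centralizer in $\T$ is commutative and does not depend on
the probes;
\item they remain Laurent polynomials after every sequence of quantum
mutations, in the sense of \S\ref{subsec: mutation}.
\end{enumerate}
\end{thm}

\subsection{Applications}

\subsubsection{Cluster integrable systems}
Goncharov and Kenyon \cite{GK} attach a classical and a quantum
integrable system to every toric Calabi-Yau threefold. Their Hamiltonians
are sums over the perfect matchings of a graph on a torus. These systems
have also been obtained from loop groups \cite{FM}, and further systems
have been obtained from them by Hamiltonian reduction \cite{BGMS}. In
physics they are the Seiberg-Witten systems of five-dimensional field
theories \cite{BGM,CDZ}. Such a theory is attached to $\C^3/G$ for every
$G$ \cite{TW}, but for non-abelian $G$ there is in general no dimer model
to start from. Theorem~\ref{thm: integrable} provides a quantum system
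for every $G$. For example, the Hessian group of order $648$ has $24$
conjugacy classes, of which $18$ have no eigenvalue $1$, so we obtain
nine commuting Hamiltonians in $23$ variables. For abelian $G$ we recover
the Hamiltonians of \cite{GK}; see \S\ref{sec: examples}.

\subsubsection{BPS states}
In physical terms $\W_j$ is the expectation value of a Wilson loop in the
Nekrasov-Shatashvili limit. It is expected to be the eigenvalue of a
quantum Hamiltonian, or equivalently to invert the quantum mirror map
\cite{NS,ACDKV,HLW}. The classical toric form of this statement, for open
Gromov-Witten invariants, is a theorem of Chan, Cho, Lau and Tseng
\cite{CCLT}. For local del Pezzo surfaces, Gr\"afnitz, Ruddat, Zaslow and
Zhou \cite{GRZZ} express the quantum mirror map through logarithmic
Gromov-Witten invariants, and Guo and Zhang \cite{GZ} treat the Wilson
loop of local $\P^2$. Theorem~\ref{thm: main} establishes the
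sheaf-theoretic statement for all quotient singularities. It also
computes the infinitely many invariants $\Omega_j(\beta)$ from the $r$
polynomials $H_j$ by an elementary recursion
(Proposition~\ref{prop: normal form}).

\subsubsection{Change of resolution}
The Hamiltonians are defined on the orbifold, so they do not depend on the
chamber. The BPS series of the different projective crepant resolutions
of $X$ are therefore normal forms of the same Laurent polynomials, taken
at different vertices of their Newton polytopes.

\begin{rem}
Our results are algebraic, and we make no claim about the convergence of
$\Psi$ or about spectra in a Hilbert space. The invariants we compute are
those of the classes $C+\beta$, which correspond to quantum $A$-periods.
We do not prove the companion prediction that the quantum $B$-periods
give the invariants of the classes $\beta$ themselves.
\end{rem}

Several ideas in the proof have earlier sources. Closing up a disc to a
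$(-1,-1)$ curve is a device from open Gromov-Witten theory \cite{LLW}.
The passage from torsion pairs to conjugations in a quantum torus is due
to Kontsevich and Soibelman \cite{KS} and to Nagao \cite{Nag}, and our
lattices play the role of the framed BPS states of \cite{GMN}. The two
tilts were suggested by Bousseau's path from the quiver region to large
volume for $\P^2$ \cite{Bou}.

\section{Proof of Theorem~\ref{thm: main}}\label{sec: proof}

\subsection{Overview}\label{subsec: overview}
Fix a chamber, an index $j$ and a probe. Let $\cD\subset D^b(\Yh)$ consist
of the complexes supported on $Z\cup C$, and let $\cD_0\subset\cD$ consist
of those supported on $Z$. We will define lattices, and their generating
function $H(\cC)$, for various hearts $\cC\subset\cD$. For the heart $\cA$
of sheaves on the orbifold, and for a certain tilt $\cB$ of the heart of
sheaves on $\Yh$, we have
\begin{equation}\label{eqn: ends}
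H(\cA)=H_j,\qquad H(\cB)=\W_j .
\end{equation}
We construct a heart $\cK$ which is a tilt of both. It is obtained from
$\cA$ by shifting a subcategory $\cP\subset\cD_0$, and from $\cB$ by
shifting a subcategory $\cQ\subset\cD_0$. Their generating functions
satisfy
\begin{align}
I(\cP)\,H(\cA)&=H(\cK)\,I(\cP),\label{eqn: P}\\
I(\cQ)\,H(\cB)&=H(\cK)\,I(\cQ).\label{eqn: Q}
\end{align}
Neither $I(\cP)$ nor $I(\cQ)$ depends on the probe, so the theorem holds
with
\[
\Psi=I(\cQ)^{-1}I(\cP).
\]

We construct probes in \S\ref{subsec: geometry} and virtual counts in
\S\ref{subsec: virtual}. Equations \eqref{eqn: P} and \eqref{eqn: Q} are
cases of a tilting formula proved in \S\ref{subsec: tilting}. The hearts
are defined in \S\ref{subsec: hearts}. The main difficulty is that
$x^\delta=1$ in $\T$, so that the usual generating functions of
Donaldson-Thomas theory diverge. In \S\ref{subsec: bounded} we show that
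$I(\cP)$ and $I(\cQ)$ do not.

\subsection{Geometry of $Y$ and of the probes}\label{subsec: geometry}

The group $K_0(\cD_0)$ is $R(G)$, with basis the simple modules $S_\rho$
at the origin. By the Koszul resolution, $\langle\ ,\ \rangle$ is its
Euler form. Let $m_j:N\to\Q$ be the generic multiplicity along $E_j$, and
put $N_1=\bigcap_j\ker m_j$.

\begin{lem}\label{lem: form}
The subspace $N_1$ is spanned by curve classes and equals its own
orthogonal complement. The form has rank $2r$. Classes satisfying
\eqref{eqn: class} exist, and we have $c_j\in N_1$ and
$\langle c_j,\cdot\,\rangle=m_j$.
\end{lem}

\textsc{Proof:} The group $K_0(\cD_0)$ is generated by the sheaves
$\O_{E_j}$, by curves, and by points, and every point has class $\delta$.
Hence $N_1$ has codimension $r$ and is spanned by curves. For a curve
class $\beta$, Riemann-Roch gives
\[
\langle\beta,\gamma\rangle=\sum_i(\beta\cdot E_i)\,m_i(\gamma).
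\]
By the negativity lemma the $E_i$ are numerically independent over $X$,
and contracted curves outside $Z$ do not meet them. So each $m_j$ is the
pairing with some element of $N_1$. This gives $N_1^\perp=N_1$ and the
rank. Finally $\chi(\O_C,\cdot\,)=m_j$, so we can take that element for
$c_j$. The first condition in \eqref{eqn: class} then determines the
classes of the other lattices.\qed

\begin{lem}\label{lem: probe}
Every compact divisor $E_j$ admits a probe.
\end{lem}

\textsc{Proof:} Let $g$ lie in the conjugacy class of $E_j$. Let $m$ be
its order and let its eigenvalues be $\zeta^a,\zeta^b,\zeta^c$, where
$\zeta=e^{2\pi i/m}$, $a,b,c>0$ and $a+b+c=m$. In eigencoordinates for
$g$, the monomial valuation with weights $(a,b,c)$ restricts on $\C(X)$
to $m$ times the order of vanishing along $E_j$ \cite{IR}. Take general
quadratic polynomials $f_1,f_2,f_3$. The map
\[
s\mapsto\bigl(s^af_1(s^m),\,s^bf_2(s^m),\,s^cf_3(s^m)\bigr)
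\]
descends to a map from the affine line with coordinate $t=s^m$ to $X$,
and this lifts to $Y$. At $t=0$ the lift meets $E_j$ transversely at a
general point. For $t\ne0$ it misses the exceptional locus, because $G$
acts freely outside finitely many lines.

The behavior at $t=\infty$ is governed by the monomial valuation with
weights $-(a+2m,b+2m,c+2m)$. Choose a smooth projective compactification
$\overline Y\supset Y$ on which this valuation has a divisor $B$ as its
center. A general map in our family extends to $\P^1\to\overline Y$ and
meets the boundary only at a general point of $B$. Evaluation at $t=1$
and $t=2$ dominates $Y\times Y$, so the map is very free. A general
deformation of it is therefore an embedding transverse to $B$
\cite[II.3.5, II.3.11, II.3.14]{Kol}. Let $C$ be its image. It still meets
the closure of the exceptional locus once, transversely, at a general
point of $E_j$, and it meets no boundary component other than $B$.

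Write $N_C=\O(n_1)\oplus\O(n_2)$ with $n_1\ge n_2>0$. The volume form has
neither zeros nor poles on $Y$. Hence it has a pole along $B$, and its
pole orders at the points of $C\cap B$ add up to
$-K\cdot C=n_1+n_2+2$.

Let $q$ be one of these points and let $k\ge1$ be the pole order there.
Blow up a smooth curve in the polar divisor which meets $C$ only at $q$
and has a general tangent direction at $q$. We can choose local
coordinates in which the polar divisor is $u=0$, the curve $C$ is
$y=z=0$, and the center is $u=y=0$. With $y'=y/u$ we have
\[
u^{-k}\,du\,dy\,dz=u^{1-k}\,du\,dy'\,dz .
\]
Thus the strict transform of $C$ meets the new divisor transversely, and
the pole order there is $k-1$. The new normal bundle is the sheaf of
sections of $N_C$ whose value at $q$ is tangent to the center. Since the
direction is general, it is $\O(n_1-1)\oplus\O(n_2)$.

After $n_1+n_2+2$ such steps, each lowering the larger summand, the form
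has no poles along $C$ and $N_C=\O(-1)\oplus\O(-1)$. Now delete the zeros
and poles of the form, together with the boundary points of the closure
of the exceptional locus. This leaves $Y\cup C$ untouched, and the result
is $\Yh$. The last exceptional divisor gives the line bundle in
(iii).\qed

\medskip

Over the free locus of $G$, the kernel of $\Phi$ is the structure sheaf of
the diagonal. So $\Phi$ glues with the identity to a functor
$D^b(\Yh)\to D^b(\Xh)$. It is an equivalence, as can be checked locally on
the coarse space of $\Xh$. Let $\cA\subset\cD$ be the heart corresponding
to coherent sheaves on $\Xh$. It is noetherian, and it contains $\O_C(n)$
for all $n$.

Let $\tau$ be the twist by the line bundle in
Definition~\ref{defn: probe}(iii). It preserves $\cA$ and acts trivially
on $\cD_0$. Since $C\setminus p\cong\mathbb A^1$, we have
\[
K_0(\cD)=R(G)\oplus\Z[\O_C],
\]
and $\tau[\O_C]=[\O_C]+\delta$. We map $K_0(\cD)$ to $N$ by sending
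$[\O_C]$ to $c_j$. This map preserves the Euler form.

\begin{lem}\label{lem: finite}
The lattices of a given class in $K_0(\cD)$ are parameterized by a
projective variety. Modulo $\delta$, only finitely many classes occur.
\end{lem}

\textsc{Proof:} Let $\O$ be the local ring of $C$ at $p$, with
uniformizer $t$, and let $L_0$ be the stalk of $\cR|_C$ at $p$. Let
$\Lambda\subset\End_\O(L_0)$ be the image of the skew group ring
$\C[V]\rtimes G$, localized at $0\in X$. The curve $C$ maps birationally to
its image in $X$, the point $p$ is its only point over $0$, and $G$ acts
freely over its general point. Hence $\Lambda$ has finite codimension in
$\End_\O(L_0)$ and contains $t^e\End_\O(L_0)$ for some $e$.

The automorphisms of $\O_{C\setminus p}$ are scalars. So isomorphism
classes of lattices are the same as non-zero finitely generated
$\Lambda$-submodules $L\subset L_0[t^{-1}]$, and $\tau$ acts as
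multiplication by $t^{-1}$. After applying a power of $\tau$ we have
$\End_\O(L_0)\cdot L=L_0$, and then $t^eL_0\subset L\subset L_0$. Such $L$
form a closed subset of a finite union of Grassmannians. Both assertions
follow.\qed

\subsection{Virtual counts}\label{subsec: virtual}

Let $\M$ be the derived stack of compactly supported complexes $E$ on $\Yh$
with $\Ext^{<0}(E,E)=0$. The volume form makes it $(-1)$-shifted
symplectic \cite{BD}, with canonical line bundle $\det\RHom(E,E)$. Let
$\widetilde\M\to\M$ be the $\mu_2$-gerbe of square roots of this line
bundle. It is \'etale over $\M$ and has a tautological orientation. It
therefore carries a monodromic mixed Hodge module $\varphi$ of vanishing
cycles \cite{BBBJ,Des}.

We use the integral identity of Kontsevich and Soibelman in the following
form, due to Descombes \cite[Theorem~1.2]{Des}. For the underlying
perverse sheaves see also \cite[Theorem~B]{KPS}.

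\begin{thm}[Descombes]\label{thm: integral}
Let $\mathfrak X$ be an oriented $(-1)$-shifted symplectic Artin stack
which is quasi-separated and locally of finite type, with affine
stabilizers. Consider its stacks of graded and filtered points,
\[
\operatorname{Grad}\mathfrak X\xleftarrow{\ \mathrm{gr}\ }
\operatorname{Filt}\mathfrak X\xrightarrow{\ \mathrm{ev}\ }\mathfrak X .
\]
Then, for the induced orientation of $\operatorname{Grad}\mathfrak X$,
\[
\mathrm{gr}_!\,\mathrm{ev}^*\varphi_{\mathfrak X}\cong
\mathbb L^{d/2}\otimes\varphi_{\operatorname{Grad}\mathfrak X},
\]
where $d$ is the rank of the positive weight part of the tangent complex.
\end{thm}

For a two step filtration $E_1\to E\to E_2$ we have $d=\chi(E_1,E_2)$. The
induced orientation comes from the isomorphism
\begin{multline}\label{eqn: det}
\det\RHom(E,E)\cong\\
\det\RHom(E_1,E_1)\otimes\det\RHom(E_2,E_2)\otimes
\det\RHom(E_1,E_2)^{\otimes2}
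\end{multline}
given by additivity and Serre duality. To apply the theorem we need
compatible lifts of our objects to $\widetilde\M$.

\begin{lem}\label{lem: orientation}
Let $k\supset\C$ be a field and let $E$ be a complex over $k$ supported on
$Z\cup C$. The line $\det\RHom(E,E)$ has a preferred trivialization up to
squares. These trivializations are compatible with field extensions, with
$\tau$, and with \eqref{eqn: det}. If $E$ is supported on $Z$, the
trivialization does not depend on the probe.
\end{lem}

\textsc{Proof:} Let $\cD_k$ be the category of such complexes. By
d\'evissage and localization, and because $C\setminus p\cong\mathbb A^1$,
its $K$-theory is a sum of copies of the $K$-theory of $k$. There is one
copy for each $S_\rho$ and one for $\O_C$. In particular
\[
K_0(\cD_k)=K_0(\cD),\qquad K_1(\cD_k)=K_0(\cD)\otimes k^* .
\]
Hence, in the Picard groupoid of virtual objects \cite{Del}, $E$ is
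isomorphic to a virtual object defined over $\C$, and the isomorphism is
unique up to $K_0(\cD)\otimes k^*$.

The functor $\det\RHom$ is additive in each variable, so it is defined on
virtual objects. An isomorphism as above therefore trivializes
$\det\RHom(E,E)$ up to $\C^*$, and constants are squares. Changing the
isomorphism by $\gamma\otimes\lambda$ multiplies the trivialization, up to
sign, by
\[
\lambda^{\chi(E,\gamma)-\chi(\gamma,E)}=\lambda^{2\chi(E,\gamma)} .
\]
So the trivialization is well defined up to squares.

Given a triangle, choose isomorphisms for $E_1$ and $E_2$ and use their
sum for $E$. Additivity and Serre duality are natural in virtual objects
and are defined over $\C$. Hence \eqref{eqn: det} is a constant in the
resulting trivializations. The other compatibilities hold because the
functors involved are exact and are defined over $\C$.\qed

\medskip

A trivialization up to squares determines a lift to $\widetilde\M$. The
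choices made in the proof spread out from the generic point of a variety
to a dense open set. Thus any family in $\M$ of objects of $\cD$ has
preferred lifts over the strata of a finite stratification, and two
systems of preferred lifts agree after a refinement.

For a graded monodromic mixed Hodge structure $H^*$, put
\[
P(H^*)=\sum_{i,n}(-1)^{i+n}\dim\operatorname{Gr}^W_nH^i\;v^n .
\]
This is additive and multiplicative, and $P(\mathbb L^{1/2})=v$. Let
$\mathfrak S\subset\M$ be a constructible set of finite type consisting of
objects of $\cD$. Stratify it by quotient stacks $[U/GL_n]$
\cite[Proposition~3.5.9]{Kre}, and cut each $U$ into pieces $U_a$ which
have preferred lifts. Define
\[
w(\mathfrak S)=\sum_U\sum_a
\frac{P\bigl(H_c^*(U_a,\varphi|_{U_a})\bigr)}
{P\bigl(H^*_c(GL_n)\bigr)}\in\Q(v).
\]
This is independent of the choices, since $GL_n$-torsors are Zariski
locally trivial. If a variety $M$ carries a family of distinct objects
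whose automorphisms are scalars, we put
\[
[M]_\vir=(v-v^{-1})\,w(M\times B\mathbb G_m)\in\Z[v^{\pm1}].
\]
A rigid object of this kind has $w=v/(v^2-1)$, so its weight is $1$.

Let $\mathfrak S_1,\mathfrak S_2$ be two constructible sets of finite type
in a common heart, of classes $\gamma_1,\gamma_2\in K_0(\cD)$. Let
$\mathfrak S_1*\mathfrak S_2$ be the set of objects having a subobject in
$\mathfrak S_1$ with quotient in $\mathfrak S_2$. Suppose that this
subobject is always unique. Then the stack of such filtrations maps
bijectively to $\mathfrak S_1*\mathfrak S_2$ and preserves stabilizers, so
it is a piecewise isomorphism. Apply Theorem~\ref{thm: integral} to
$\widetilde\M$ and restrict to $\mathfrak S_1\times\mathfrak S_2$ by base
change. By Lemma~\ref{lem: orientation} and the Thom-Sebastiani theorem,
we obtain
\begin{equation}\label{eqn: product}
w(\mathfrak S_1*\mathfrak S_2)=
v^{\langle\gamma_1,\gamma_2\rangle}\,w(\mathfrak S_1)\,w(\mathfrak S_2).
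\end{equation}

\begin{rem}\label{rem: independence}
The measure $w$ is invariant under $\tau$. On $\cD_0$ it does not depend
on the probe, because complexes supported in $Y$ form an open substack of
$\M$. If we change the chamber, the resulting equivalence between the two
threefolds $\Yh$ is the identity on a dense open set, so it matches their
Calabi-Yau structures. Hence $w$, viewed on the orbifold, does not depend
on the chamber. The same is then true of $H_j$.
\end{rem}

\subsection{The tilting formula}\label{subsec: tilting}

We call the heart $\cC$ of a bounded t-structure on $\cD$ \emph{admissible}
if it is preserved by $\tau$ and its objects restrict to sheaves on
$\Yh\setminus Z$. Then $\cC_0=\cC\cap\cD_0$ is a Serre subcategory. A
\emph{$\cC$-lattice} is an object of $\cC$ which is isomorphic to $\O_C$ off
$Z$ and has no non-zero subobject in $\cC_0$.

A collection of objects is \emph{constructible} if its members of each
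class $\gamma\in K_0(\cD)$ form a constructible set of finite type. For a
constructible $\cG\subset\cC_0$, and for the collection $\cL$ of
$\cC$-lattices when it is constructible, put
\[
I(\cG)=\sum_{\gamma}w(\cG_\gamma)\,x^\gamma,\qquad
H(\cC)=(v-v^{-1})\sum_{\gamma\bmod\delta}w(\cL_\gamma)\,x^\gamma .
\]
The second sum makes sense because $\tau$ identifies $\cL_\gamma$ with
$\cL_{\gamma+\delta}$. By definition $H(\cA)=H_j$.

Let $\mathsf M\subset N_\Z$ be a submonoid. Let $\deg$ be a linear function
on $N$ which is positive on $\mathsf M\setminus0$, and such that only
finitely many elements of $\mathsf M$ have degree below any given bound.

\begin{prop}\label{prop: tilting}
Let $\cC$ be admissible and let $({}^\perp\cG,\cG)$ be a torsion pair in
$\cC$ with $\cG\subset\cC_0$. Let $\cC'=\langle\cG[1],{}^\perp\cG\rangle$ be
the tilt. Let $\cE$ be the collection of objects of $\cC$ which are
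isomorphic to $\O_C$ off $Z$ and whose subobjects in $\cC_0$ all lie in
$\cG$. Assume that:
\begin{enumerate}[(i)]
\item the non-zero objects of $\cG$ have classes in $\mathsf M\setminus0$,
and those of bounded degree form a constructible set of finite type;
\item the $\cC$-lattices are constructible, and their classes lie in
finitely many translates of $\mathsf M$;
\item every object of $\cE$ has a largest subobject in $\cC_0$.
\end{enumerate}
Then $\cC'$ is admissible and satisfies (ii), and
\[
I(\cG)\,H(\cC)=H(\cC')\,I(\cG).
\]
\end{prop}

\textsc{Proof:} Admissibility is clear. Let $\cL$ and $\cL'$ be the
collections of lattices for $\cC$ and $\cC'$. A $\cC'$-lattice has no
subobject in $\cG[1]$, so it lies in ${}^\perp\cG$. An object of
${}^\perp\cG$ receives no non-zero map from $\cC'_0$ exactly when it
receives none from ${}^\perp\cG\cap\cC_0$. Hence
$\cL'=\cE\cap{}^\perp\cG$.

We claim that
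\[
\cG*\cL=\cE=\cL'*\cG,
\]
with a unique decomposition of each object on both sides. On the left,
the subobject is the one given by (iii). On the right, it is the torsion
part for the pair $({}^\perp\cG,\cG)$. Conversely, extensions of either
kind lie in $\cE$, because $\cG$ is closed under subobjects and extensions.

By (i) and (ii), each $\cE_\gamma$ is a finite disjoint union of sets
$\cG_\alpha*\cL_{\gamma-\alpha}$. So $\cE$ is constructible, and its classes
lie in finitely many translates of $\mathsf M$. The set $\cL'_\gamma$ is the
complement in $\cE_\gamma$ of the finitely many non-empty sets
$\cL'_{\gamma-\alpha}*\cG_\alpha$ with $\alpha\ne0$. It is therefore
constructible, by induction on the degree. The formula follows by
computing $w(\cE_\gamma)$ in two ways using \eqref{eqn: product}.\qed

\subsection{The hearts $\cB$ and $\cK$}\label{subsec: hearts}

Consider the category of coherent sheaves on $\Yh$ supported on $Z\cup C$.
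Let $\cT$ consist of the sheaves of dimension at most one whose non-zero
quotients supported on $Z$ all have $\chi>0$. It is closed under quotients
and extensions, so it is the torsion class of a torsion pair $(\cT,\cF)$.

Every sheaf which is not supported on $Z$ receives a non-zero map from
$\O_C(-n)\in\cT$ for large $n$. Indeed, there is such a map over the affine
curve $C\setminus p$, and it extends after we impose a zero of high order
at $p$. Using Harder-Narasimhan filtrations, we conclude that $\cF$
consists of the sheaves supported on $Z$ whose subsheaves of dimension at
most one all have $\chi\le0$. Define the admissible heart
\[
\cB=\langle\cF[1],\cT\rangle .
\]

\begin{lem}\label{lem: B}
The $\cB$-lattices with $\chi=1$ are the sheaves parameterized by the spaces
$M_j(\beta)$. Hence $H(\cB)=\W_j$. Every object of $\cB$ has a largest
subobject in $\cB_0$.
\end{lem}

\textsc{Proof:} A $\cB$-lattice is a sheaf $L$ of dimension one, isomorphic
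to $\O_C$ off $Z$, with two properties: its subsheaves supported on $Z$ have
$\chi\le0$, and its non-zero quotients supported on $Z$ have $\chi>0$. For
any subsheaf $L'\subset L$, either $L'$ is supported on $Z$, or $L/L'$ is
supported on the union of $Z$ and a finite set. So when $\chi(L)=1$, the two
properties say that $\chi(L')\le0$ for every proper subsheaf. This is
stability, for any polarization. Conversely, a stable sheaf of
multiplicity one along $C$ is a line bundle on $C\setminus p$, and so it is
trivial there. Each $\tau$-orbit contains exactly one lattice with $\chi=1$,
so $H(\cB)=\W_j$.

Given $E\in\cB$, divide first by $\cH^{-1}(E)[1]$, and then by the largest
subsheaf of $\cH^0(E)$ lying in $\cT\cap\cD_0$. The quotient receives no
non-zero map from $\cB_0$. This proves the last assertion.\qed

\medskip

Here and below $\cH^i$ denotes cohomology sheaves on $\Yh$. We write $h^i$
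for cohomology with respect to $\cA$. If $F$ is a sheaf, then $h^i(F)=0$
unless $0\le i\le\dim F$, and $\dim F\le2$. It follows that an object of
$\cA$ has $\cH^i=0$ unless $-2\le i\le0$. In particular $\cH^0$ is right exact
on $\cA$, so
\[
\cU=\{A\in\cA:\ \cH^0(A)\in\cT\}
\]
is closed under quotients and extensions. Since $\cA$ is noetherian, we get
a torsion pair $(\cU,\cP)$ in $\cA$. The sheaves $\O_C(-n)$ lie in $\cU$, so
the argument used for $\cF$, carried out on $\Xh$, shows that
$\cP\subset\cA_0$. Define
\[
\cK=\langle\cP[1],\cU\rangle .
\]

\begin{lem}\label{lem: K}
The heart $\cK$ is the tilt of $\cB$ at a torsion pair with torsion-free
class
\[
\cQ=\{B\in\cB_0:\ h^0(B)\in\cP,\ h^1(B)\in\cU,\
h^i(B)=0\text{ for }i\ne0,1\}.
\]
The subcategories $\cP$ and $\cQ$ of $\cD_0$ do not depend on $j$ or on the
probe.
\end{lem}

\textsc{Proof:} If $E\in\cD^{\le0}_\cA$, then $\cH^i(E)=0$ for $i>0$ and
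$\cH^0(E)=\cH^0(h^0(E))$. The definition of $\cU$ therefore says that
\[
\cD^{\le0}_\cK=\cD^{\le0}_\cA\cap\cD^{\le0}_\cB .
\]
The category $\cD^{\le-1}_\cB$ is generated under extensions by $\cT[1]$ and
by sheaves shifted by two or more. All of these lie in $\cD^{\le0}_\cA$,
because the sheaves in $\cT$ have dimension at most one. Thus
\[
\cD^{\le-1}_\cB\subset\cD^{\le0}_\cK\subset\cD^{\le0}_\cB .
\]
By \cite[Lemma~1.1.2]{Pol}, this means that $\cK$ is the tilt of $\cB$ with
torsion-free class $\cB\cap\cK[-1]$. That class lies in $\cD_0$ because both
hearts are admissible, and so it equals $\cQ$. Finally, an object of $\cA_0$
lies in $\cP$ exactly when it has no non-zero subobject in $\cU$. So both
$\cP$ and $\cQ$ are defined within $\cD_0$.\qed

\subsection{Boundedness of $\cP$ and $\cQ$}\label{subsec: bounded}

All complexes in this subsection lie in $\cD_0$, and classes are taken in
$N$. Write $\gamma\ge0$ if $\gamma\in N^+$. Fix an integral element of
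$\mathfrak c$ and call it $\deg$. Since $\mathfrak c$ is open, $\deg$ is
positive on $N^+\setminus0$, and only finitely many elements of $N^+$ have
degree below a given bound.

\begin{prop}\label{prop: bounded}
The categories $\cP$ and $\cQ$ satisfy condition (i) of
Proposition~\ref{prop: tilting} with $\mathsf M=N^+$.
\end{prop}

We compare modules with sheaves by restricting to a general determinantal
surface. Let $\theta\in\mathfrak c$ be integral and let $\Sigma\subset Y$ be
a non-empty finite set. The module $\bigoplus_{y\in\Sigma}\Phi(\O_y)$ is
$\theta$-semistable. So some semi-invariant of weight $k\theta$, with $k>0$,
does not vanish on it \cite{King}, and we may take this semi-invariant to
be the determinant of a matrix over the path algebra of the McKay quiver
\cite{SV}. The matrix defines a map
\[
\sigma:\cR^-\to\cR^+
\]
between direct sums of the bundles $\cR_\rho$, which is invertible at every
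point of $\Sigma$. It also defines a natural map $A^-\to A^+$ for every
module $A$, where $A^\pm$ are the corresponding sums of multiplicity spaces.
If $A$ has finite length, then
\[
\dim A^+-\dim A^-=k\theta(A).
\]

For a complex $E$, put $E_\sigma=E\otimes^L\operatorname{coker}\sigma$. Then
$R\Gamma(E_\sigma)$ is the cone of $\sigma$ acting on $\Phi(E)$, and so
$\chi(E_\sigma)=k\theta(E)$. We say that $\sigma$ is \emph{general} if
$\Sigma$ meets every associated subvariety of each of the finitely many
sheaves under discussion. For such a sheaf $F$, the complex $F_\sigma$ is a
sheaf of dimension less than $\dim F$. In particular
$\dim F_\sigma\le1$.

\begin{lem}\label{lem: estimates}
Let $F$ be a sheaf supported on $Z$, of dimension at most $d$.
\begin{enumerate}[(a)]
\item A general $\sigma$ is injective on $h^0(F)$ and surjective on $h^d(F)$.
Submodules of $h^0(F)$ have class $\ge0$, and quotients of $h^d(F)$ have
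class $\le0$.
\item If $H^0(F_\sigma)=0$ for all general $\sigma$, then every subsheaf of
$F$ has class $\le0$. If $H^1(F_\sigma)=0$ for all general $\sigma$, then
every quotient of $F$ has class $\ge0$.
\item If $d\le1$ then $[F]\ge0$. If $[F]=0$ then $F$ has finite length.
\item Let $F$ range over sheaves in $\cF$ whose classes lie in a finite set
and whose subsheaves have degree bounded above. Then $\chi(F)$ is bounded
above.
\end{enumerate}
\end{lem}

\textsc{Proof:} Part (a) follows from the cohomology sequence of
\[
0\to\cR^-\otimes F\to\cR^+\otimes F\to F_\sigma\to0,
\]
applied for every integral $\theta\in\mathfrak c$.

For (b), an exact sequence $0\to F'\to F\to F''\to0$ stays exact after
applying $(\ )_\sigma$ with $\sigma$ general. The three resulting sheaves
have dimension at most one. In the first case $H^0(F'_\sigma)=0$, so
$\chi(F'_\sigma)\le0$. In the second case $H^1(F''_\sigma)=0$, so
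$\chi(F''_\sigma)\ge0$.

For (c), the line bundle $\bigotimes_\rho(\det\cR_\rho)^{\theta(\rho)}$ is
$\pi$-ample by the GIT construction of $Y$. On sheaves of dimension at most
one, $\theta$ is the degree with respect to it. Moreover, if $[F]=0$ then
all $m_j(F)$ vanish, so $\dim F\le1$.

For (d), polarize $Y$ by the line bundle attached to $\deg$. Let
$T\subset F$ be the largest subsheaf of dimension at most one. Then
$\chi(T)\le0$ because $F\in\cF$. Also $[T]\ge0$ and $\deg T$ is bounded. So
the pure sheaf $\overline F=F/T$ again has class in a finite set, and its
subsheaves have degree bounded above. Its multiplicities are bounded, so it
lives on a fixed projective thickening of $Z$. By Riemann-Roch, $\deg$
differs from the linear coefficient of the Hilbert polynomial by a linear
combination of the $m_j$. Hence the Harder-Narasimhan slopes of
$\overline F$ are bounded above. Since its class lies in a finite set, they
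are also bounded below. The Le Potier-Simpson estimate
\cite[\S3.3]{HL}, applied to $\overline F$ and to its dual
$\mathcal{E}xt^1(\overline F,\O_Y)$, bounds the dimensions of
$H^0(\overline F)$ and $H^2(\overline F)$. This bounds $\chi(F)$ from
above.\qed

\medskip

We will use repeatedly that the class of a complex in $R(G)$ is determined
by its class in $N$ together with its Euler characteristic.

\medskip

\textsc{Proof of Proposition~\ref{prop: bounded}:} \emph{The category
$\cP$.} Let $A\in\cP$ be non-zero. Put $F=\cH^0(A)$, and let $F'$ be its
largest quotient in $\cF$. Then $F'\ne0$, since $A\notin\cU$.

The truncation $A_{<0}$ has cohomology sheaves in degrees $-1$ and $-2$, so
$h^i(A_{<0})=0$ for $i\ge2$. The triangle $A_{<0}\to A\to F$ then gives
$h^1(F)=h^2(F)=0$. The kernel of $F\to F'$ has dimension at most one, so
$h^1(F')=h^2(F')=0$ as well. Thus $F'\in\cA$. In fact $F'\in\cP$, because
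$\Hom(U,F')=\Hom(\cH^0(U),F')=0$ for $U\in\cU$.

We have obtained a non-zero map of modules $A\to F'$ whose kernel and image
lie in $\cP$. By Lemma~\ref{lem: estimates}(a) and induction on the length,
\begin{equation}\label{eqn: injective}
\text{a general $\sigma$ is injective on any given object of $\cP$.}
\end{equation}
Hence $R\Gamma(A_\sigma)$ is a vector space of dimension $k\theta(A)$ in
degree zero. The cohomology sheaves of $A_\sigma$ lie in non-positive
degrees and have dimension at most one, so this vector space surjects onto
$H^0(F_\sigma)$. Therefore $k\theta(A)\ge\chi(F_\sigma)=k\theta(F)$. Together
with parts (a) and (c) of the lemma, this gives
\[
[A]\ge[F]\ge[F']\ge0,\qquad [F']\ne0 .
\]
In particular $[A]\in N^+\setminus0$.

Now suppose that $\deg A\le e$. Then $[F']$ lies in a finite set. Since
$h^1(F')=h^2(F')=0$, we have $H^1(F'_\sigma)=0$. By (b), every subsheaf of
$F'$ has degree at most $e$. By (d), $\chi(F')$ is bounded above, so the
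module $F'$ has bounded length. The image of $A\to F'$ is a non-zero object
of $\cP$, so the kernel has degree at most $e-1$. By induction on $e$, the
length of $A$ is bounded.

\emph{The category $\cQ$.} Let $B\in\cQ$, and put $F=\cH^{-1}(B)\in\cF$ and
$T=\cH^0(B)\in\cT$. The triangle $F[1]\to B\to T$ gives $h^0(F)=0$ and an
exact sequence
\[
0\to h^1(F)\to h^0(B)\to h^0(T)\to h^2(F)\to h^1(B)\to h^1(T)\to0 .
\]
Thus $h^1(F)\in\cP$, and a general $\sigma$ is injective on it by
\eqref{eqn: injective}. Since $h^0(F)=0$, it follows that
$H^0(F_\sigma)=0$. By (b), every subsheaf of $F$ has class $\le0$. So
\[
[B]=[T]+(-[F])
\]
is a sum of two elements of $N^+$. If $[B]=0$, then $F$ and $T$ have finite
length. In that case $F=0$, and $B=T$ lies in both $\cU$ and $\cP$, so $B=0$.

Now suppose that $\deg B\le e$. By (a) and the exact sequence,
$[h^1(B)]\le0$, and so $[h^0(B)]\le[B]$. By the first half of the proof,
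$h^0(B)$ has bounded length, and hence so does its submodule $h^1(F)$. By
(d), $\chi(F)$ is bounded above, so $h^2(F)$ has bounded length too. The
sheaf $T$ has bounded degree and positive Harder-Narasimhan slopes. Serre
duality and the Le Potier-Simpson estimate then bound the length of
$h^1(T)$. Therefore $h^1(B)$ has bounded length, and $B$ lies in a bounded
family.

\emph{Constructibility.} In a bounded family, the cohomology sheaves, the
cohomology modules and the Harder-Narasimhan filtrations are flat over the
strata of a finite stratification. So membership in $\cT$, $\cF$, $\cU$ and
$\cB$ is constructible. A module lies outside $\cP$ exactly when it has a
non-zero submodule in $\cU$, and this is constructible by Chevalley's
theorem. The claim for $\cQ$ then follows from Lemma~\ref{lem: K}.\qed

\medskip

We can now apply Proposition~\ref{prop: tilting} to $(\cA,\cP)$ and to
$(\cB,\cQ)$. Condition (i) has just been proved. For $\cA$, condition (ii) is
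Lemma~\ref{lem: finite}, and (iii) holds because $\cA$ is noetherian. For
$\cB$, both conditions follow from Lemma~\ref{lem: B}, since stable sheaves
of a given class are bounded and effective curve classes lie in $N^+$. This
proves \eqref{eqn: P} and \eqref{eqn: Q}. By Lemma~\ref{lem: K} and
Remark~\ref{rem: independence}, the series $I(\cP)$ and $I(\cQ)$ depend only
on the chamber. Together with \eqref{eqn: ends}, this proves
Theorem~\ref{thm: main}.\qed

\section{The integrable system}\label{sec: integrable}

\subsection{Commutativity and normal forms}\label{subsec: normal}

Let $\Th_1\subset\Th$ be the subalgebra of series with exponents in $N_1$. By
Lemma~\ref{lem: form}, it is commutative and contains every $\W_j$. The
series $\Psi$ is the same for all $j$, so Theorem~\ref{thm: main} shows that
the $H_j$ commute. It also shows that
\[
H_j=x^{c_j}+\text{terms with exponents in }c_j+(N^+\setminus0).
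\]
The classes $c_j$ are linearly independent modulo the kernel of the form,
because $\langle c_j,\O_{E_i}\rangle=\delta_{ij}$. The center of $\T$ is
spanned by the monomials with exponents in this kernel. So in a non-zero
polynomial in the $H_j$ with central coefficients, the terms of lowest
degree cannot cancel. This proves Theorem~\ref{thm: integrable}(i).

Suppose that $f\in\Th$ commutes with every $\W_j$. Subtract from $f$ its terms
with exponents in $N_1$. The remainder still commutes with every $\W_j$, so
its part of lowest degree commutes with every $x^{c_j}$. The exponents
$\gamma$ of that part satisfy $m_j(\gamma)=\langle c_j,\gamma\rangle=0$ for
all $j$, so they lie in $N_1$. Hence the remainder is zero. The centralizer
of $H_1,\dots,H_r$ in $\T$ is therefore
\[
\T\cap\Psi^{-1}\,\Th_1\,\Psi,
\]
which proves Theorem~\ref{thm: integrable}(ii).

Note that $c_j$ is the exponent of $H_j$ on which $\theta\in\mathfrak c$ is
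smallest, and that $N_1$ is the orthogonal complement of $c_1,\dots,c_r$. The
next result shows that the BPS invariants can also be read off from the
Hamiltonians and $\theta$, without knowing $\Psi$.

\begin{prop}\label{prop: normal form}
The series $\W_j$ is the only element of $\Th_1$ conjugate to $H_j$ by a
series with exponents in $N^+$ and constant term $1$. Each $\Omega_j(\beta)$
can be computed from $H_1,\dots,H_r$ by finitely many conjugations by
binomials.
\end{prop}

\textsc{Proof:} Suppose that $U\W_j=\W'U$, where $\W'\in\Th_1$ and $U$ is such
a series. Let $U_1$ be the part of $U$ with exponents in $N_1$. Then
$U_1\W_j=\W'U_1$. Since $U_1$ is invertible and $\Th_1$ is commutative, we get
$\W'=\W_j$.

For the recursion, write $H_i=\sum_\gamma a_{i,\gamma}x^{c_i+\gamma}$. Suppose
that, after a simultaneous conjugation, $a_{i,\gamma}=0$ for all $i$ and all
$\gamma\notin N_1$ of degree less than $e$. Let $\gamma\notin N_1$ have degree
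$e$, and put $d_i=v^{m_i(\gamma)}-v^{-m_i(\gamma)}$. Some $d_i$ is non-zero.
The coefficient of $x^{c_i+c_j+\gamma}$ in $[H_i,H_j]=0$ gives
$a_{j,\gamma}d_i=a_{i,\gamma}d_j$. So there is a single scalar $b$ with
$a_{i,\gamma}=bd_i$ for all $i$. Conjugation by $1+bx^\gamma$ removes all of
these terms and changes nothing else in degree at most $e$. The process
converges to elements of $\Th_1$, which are the $\W_j$ by uniqueness.\qed

\subsection{Mutations}\label{subsec: mutation}

Let $\cC$ be an admissible heart. Let $S\in\cC_0$ be a simple object with
$\Ext^1(S,S)=0$ and with non-zero class in $N$. The direct sums of copies of
$S$ form a torsion-free class $\cG$, and we call the tilt $\cC'$ the
\emph{mutation} of $\cC$ at $S$. The series $I(\cG)$ is the quantum
dilogarithm
\[
\mathbb E(x^{S})=\sum_{n\ge0}
\frac{v^{n^2}\,x^{nS}}{(v^{2n}-1)(v^{2n}-v^2)\cdots(v^{2n}-v^{2n-2})}.
\]
Conjugation by $\mathbb E(x^S)$ is the quantum mutation of Fock and
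Goncharov, up to the monomial change of variables that passes to the simple
objects of $\cC'_0$ \cite{FG,KS}. The precise form of
Theorem~\ref{thm: integrable}(iii) is as follows.

\begin{prop}
Let $\cC$ be obtained from $\cA$ by successive mutations at $S_1,\dots,S_n$.
Then the result of conjugating $H_j$ successively by
$\mathbb E(x^{S_1}),\dots,\mathbb E(x^{S_n})$ is $H(\cC)$, and this is a
Laurent polynomial with coefficients in $\Q(v)$.
\end{prop}

\textsc{Proof:} We show by induction that the lattices are constructible
and have finitely many classes modulo $\delta$. For $\cA$ this is
Lemma~\ref{lem: finite}. Assume it for $\cC$, and let $\cC'$ be the mutation
at $S$. We apply Proposition~\ref{prop: tilting} with
$\mathsf M=\Z_{\ge0}[S]$. Conditions (i) and (ii) are clear. Condition (iii)
holds because a subobject $S^{\oplus h}\subset E$ has
$h\le\dim\Hom(S,E)$. Thus
\[
H(\cC')=\mathbb E(x^S)\,H(\cC)\,\mathbb E(x^S)^{-1}.
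\]
Every $\cC'$-lattice $L'$ is an extension
\[
0\to S^{\oplus h}\to L'\to L\to0
\]
in which $L$ is a $\cC$-lattice. Since $\Hom(L',S)=0$, we have
$h\le\dim\Ext^1(L,S)$. This dimension is invariant under $\tau$, so it is
bounded as $L$ varies. Hence the $\cC'$-lattices also have finitely many
classes modulo $\delta$.\qed

\section{The cases $G=\Z_3$ and $G=\Z_3\times\Sigma_3$}\label{sec: examples}

We first let $G$ be any diagonal group with $r>0$, acting on coordinates
$z_1,z_2,z_3$. The invariant $z_1z_2z_3$ is a uniformizer of $C$ at $p$. Near
the origin, a lattice is therefore a sum of free modules of rank one over
the local ring of $C$, one for each character of $G$. In each triangle
$z_1z_2z_3$ of the McKay quiver, exactly one arrow acts by a non-unit. These
arrows form a perfect matching of the dual hexagonal graph. The matchings
which occur are those in the homology class determined by $E_j$.

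Let $S_\rho$ be a quotient of a lattice $L$. The three arrows into $\rho$ are
then non-units, so all other arrows in the Koszul complex of $L$ at $\rho$
are units. It follows that $\RHom(L,S_\rho)=\C$. The object $S_\rho$ is
spherical, since $G$ acts non-trivially on each coordinate. So the kernel of
$L\to S_\rho$ is the image of $L$ under an inverse spherical twist. Any two
lattices are connected by such steps, and $\O_C$ is rigid. Hence every
lattice is rigid and has weight $1$. Thus $H_j$ is the sum of the monomials
of the perfect matchings in one homology class. Up to a central monomial,
this is the quantum Hamiltonian of \cite{GK}.

For the scalar group $G=\Z_3$, the resolution is the canonical bundle of
$\P^2$, and there are three lattices modulo $\tau$. We get
\[
H=\xi+\eta+v^{-1}\xi^{-1}\eta^{-1},\qquad \xi\eta=v^2\eta\xi,
\]
where $\xi=x^{c}$. The class of a line is $-3c$, so
\[
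\W=\xi\,\bigl(1+\Omega(1)\,\xi^{-3}+\Omega(2)\,\xi^{-6}+\cdots\bigr).
\]
The constant term is a trace on $\Th$. By Theorem~\ref{thm: main}, $H^n$ and
$\W^n$ therefore have the same constant term. For $n=3$ and $n=6$ this reads
\begin{align*}
3(v+v^{-1})&=3\,\Omega(1),\\
6(v^4+v^{-4})+21(v^2+v^{-2})+36&=6\,\Omega(2)+15\,\Omega(1)^2 .
\end{align*}
We find
\[
\Omega(1)=v+v^{-1},\qquad \Omega(2)=v^4+v^2+1+v^{-2}+v^{-4}.
\]
These are the symmetrized Poincar\'e polynomials of the $\P^1$ of lines and
the $\P^4$ of conics through $p$. Up to sign, they agree with the
coefficients of the quantum mirror map computed in \cite{GRZZ}.

For a non-abelian example, take the group $\Sigma_3\subset SO(3)$ treated in
\cite[\S4]{BG} and adjoin the scalar $\omega=e^{2\pi i/3}$. The group
$G=\Z_3\times\Sigma_3$ has $r=2$. The divisor $E_1$ corresponds to $\omega$.
The divisor $E_2$ corresponds to the product $g$ of $\omega^2$ with a
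transposition, which has order six and weights $(4,1,1)$. The preimage of
the probe for $E_2$ has three branches at the origin. Let $s$ be a parameter
on the branch preserved by $g$, chosen to be an eigenvector of $g$. The
character of $\langle g\rangle$ on $s$ extends to a character $\epsilon$ of
$G$. Let $U$ be the standard representation of $\Sigma_3$. The nine
irreducible representations of $G$ are $\epsilon^n$ for $n\in\Z_6$ and
$\epsilon^nU$ for $n\in\Z_3$.

Filter the rational functions on the three branches by their order of
vanishing. The layer of order $n$ is the induced representation
$\epsilon^n\oplus\epsilon^nU$. Now restrict to the diagonal subgroup
$\Z_3\times\Z_3$ of index two. This puts us in the situation above, with
$z_1,z_2,z_3$ all of order one. Each of the three characters in one layer is
joined by an arrow to each of the three characters in the next. So a lattice
containing a function of order $n$ contains all functions of higher order.

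A lattice is thus given by an integer $n$ and a non-zero subrepresentation of
the $n$th layer. By Frobenius reciprocity, $\RHom(L,S)=\C$ for every simple
quotient $S$ of a lattice $L$, so again all weights are $1$. Therefore
\[
H_2=\sum_{n=0}^{5}\Bigl(x^{\gamma_n}+x^{\gamma_n-\epsilon^n}
+x^{\gamma_n-\epsilon^nU}\Bigr),\qquad
\gamma_{n+1}=\gamma_n-\epsilon^n-\epsilon^nU,
\]
where $\gamma_n$ is the class of the lattice of all functions of order at
least $n$. Six consecutive layers add up to the regular representation, so
$\gamma_6=\gamma_0$. By Theorem~\ref{thm: integrable}, this polynomial with
eighteen terms commutes with a second, independent Laurent polynomial $H_1$,
and the two form a quantum integrable system on the McKay quiver of $G$.

\end{document}
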